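\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\fC{\mathfrak C}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cZ{\mathcal Z}
\def\eps{\varepsilon}
\def\om{\omega}
\def\ka{\kappa}
\def\lc{\lesssim}
\def\jb#1{\langle #1\rangle}

\begin{document}
\title[Spherical means on stratified groups]{Spherical means on stratified groups:\\ Generic boundedness and instability of the maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 22E25, 43A80}

\begin{abstract}
Let $G$ be a stratified group of arbitrary step whose first layer has dimension at least four. We prove that for almost every convex hypersurface with nonvanishing curvature in that layer, the maximal function generated by its dilates is bounded on $L^p(G)$ in a range which includes $p\ge2$. The word ``almost'' cannot be dropped: on free nilpotent groups of large step the maximal function of the Euclidean sphere is unbounded on $L^2$.
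\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a stratified (Carnot) group of step $\sigma$, with Lie algebra $\g=\g_1\oplus\dots\oplus\g_\sigma$. We identify $\g_1$ with $\R^d$ by a basis $X_1,\dots,X_d$ of left invariant vector fields, and write $\cL=-\sum X_j^2$. For a real function $h\in C^\infty(S^{d-1})$ put
\[\gamma(\om)=e^{h(\om)}\om,\qquad \Sigma_h=\gamma(S^{d-1})\subset\g_1 .\]
We call $h$ \emph{admissible} if $\Sigma_h$ has nonvanishing Gaussian curvature. Every smooth closed convex hypersurface with nonvanishing curvature which surrounds the origin is of this form, and $h=0$ gives the Euclidean sphere. The means over the dilates of $\Sigma_h$ and their maximal function are
\[A_tf(x)=\int_{S^{d-1}}f\big(x\exp(t\gamma(\om))\big)\,d\om,\qquad M_hf=\sup_{t>0}|A_tf| .\]
A bound for $M_h$ implies the same bound for any smooth density on $\Sigma_h$.

For abelian $G$ and $d\ge3$, Stein \cite{St} proved that $M_0$ is bounded on $L^p$ exactly when $p>\frac d{d-1}$. Nevo and Thangavelu \cite{NeTh} raised the problem on the Heisenberg groups $\mathbb H^n$, $n\ge2$, where Stein's range was obtained by M\"uller and Seeger \cite{MS} and by Narayanan and Thangavelu \cite{NaTh}. Anderson, Cladek, Pramanik and Seeger \cite{ACPS} showed that this range is stable when the surface is moved into a tilted hyperplane. Ryu and Seeger \cite{RS1} established it for horizontal spheres in all groups of step two with $d\ge3$. Further results on tilted and lifted spheres in step two are in \cite{RSS,RS2,Ryu,Kim}.

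These proofs depend on explicit knowledge of the underlying Fourier integral operators, which is not available in higher step. There the general theory \cite{Ch,CNSW} provides a small amount of smoothing. This suffices for the lacunary maximal function \cite{GHW}, whereas the full supremum costs half a derivative in $L^2$. We know of no published bound for $M_h$, for any finite $p$, that covers groups of arbitrary step. Our main result is such a bound. Let $\cP_D$ be the space of real polynomials on $\R^d$ of degree at most $D$.

\begin{thm}\label{main}
Let $d\ge4$. There are $D\in\mathbb N$ and $p_0<2$, depending only on $G$, with the following property. Fix any $h_0\in C^\infty(S^{d-1})$. For Lebesgue almost every $q\in\cP_D$ such that $h=h_0+q$ is admissible, $M_h$ is bounded on $L^p(G)$ for all $p>p_0$.
\end{thm}

The exceptional set is really present, and it can contain the most symmetric surface.

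\begin{thm}\label{counter}
There is an absolute constant $\sigma_0$ such that, for every $d\ge2$, the operator $M_0$ on the free nilpotent group with $d$ generators and step $\sigma_0$ is unbounded on $L^p$ for $1\le p\le2$.
\end{thm}

On the other hand, no surface misses the $L^2$ estimate by a positive number of derivatives.

\begin{thm}\label{every}
Let $d\ge3$. For every admissible $h$ and every $\eps>0$,
\[\big\|\sup_{1\le t\le2}|A_tf|\big\|_{L^2(G)}\le C\|(1+\cL)^\eps f\|_{L^2(G)} .\]
\end{thm}

{\it Remarks.} (i) For $d\ge4$, on the groups of Theorem \ref{counter}, the $L^2$ maximal inequality fails for the sphere and holds for real analytic surfaces arbitrarily close to it. This contrasts with the stability found in \cite{ACPS}.

(ii) Theorem \ref{main} says that the exceptional functions $h$ form a shy set in the sense of \cite{HSY}. Countable unions of shy sets are shy, and the maximal inequality passes from free nilpotent groups to their quotients by transference. So for $d\ge4$ almost every admissible $h$ works on $L^2$ for all stratified groups with $d$ generators at once.

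(iii) We do not decide whether $M_0$ is bounded for $p>2$ on every stratified group. Theorem \ref{main} leaves out $d=2,3$, and our value of $p_0$ is not claimed to be optimal.

\medskip
{\it This paper.} In \S\ref{est} we decompose the means in frequency and state the main estimates, and \S\ref{idea} explains the method. A one-scale inequality is proved in \S\ref{step}. In \S\ref{proofs} we iterate it and then average over the perturbation $q$. Theorems \ref{main} and \ref{every} are deduced in \S\ref{global}, and Theorem \ref{counter} is proved in \S\ref{sphere}. The appendix contains a covering lemma.

\section{Main estimates}\label{est}

We write $m=d-1$ and $\jb B=(1+B^2)^{1/2}$. The symbol $\|\cdot\|$ denotes an $L^2$ norm or an operator norm between $L^2$ spaces. Constants may depend on $G$, on a small $\eps>0$ and on a large $N$. They are uniform for $h$ in compact sets of admissible functions.

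Let $P_j=-iX_j$, so that $f(x\exp v)=e^{iv\cdot P}f(x)$. Let $\beta_0$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\beta(\zeta)=\beta_0(\zeta)-\beta_0(2\zeta)$. For $T=2,4,8,\dots$ set
\begin{equation}\label{AT}
\begin{aligned}
A^T_tf(x)&=\int e^{it\gamma(\om)\cdot P}\beta(\om\cdot P/T)f(x)\,d\om\\
&=\iint f(x\exp r\om)\,k_T(r-te^{h(\om)})\,dr\,d\om ,
\end{aligned}
\end{equation}
where $k_T(r)=\frac1{2\pi}\int e^{-ir\zeta}\beta(\zeta/T)\,d\zeta$. Define $A^1_t$ in the same way with $\beta_0$. Then $A_t=\sum_{T\ge1}A^T_t$. Fix $\chi\in C_c^\infty(\frac12,3)$ equal to $1$ on $[1,2]$, and regard $\cA^Tf(x,t)=\chi(t)A^T_tf(x)$ as an operator from $L^2(G)$ to $L^2(G\times\R)$. Its Fourier transform in $t$ is
\begin{equation}\label{FT}
\widehat{\cA^Tf}(\tau)=\int\widehat\chi(\tau-\gamma(\om)\cdot P)\,\beta(\om\cdot P/T)f\,d\om .
\end{equation}
Outside a set $I_T=\{C^{-1}T\le|\tau|\le CT\}$ the integrand has norm $O((T+|\tau|)^{-N})\|\beta(\om\cdot P/T)f\|$.

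\begin{proposition}\label{mainprop}
Let $T\ge2$.

(i) If $d\ge3$ and $h$ is admissible, then $\|\cA^T\|\lc T^{-1/2+\eps}$.

(ii) Let $d\ge4$. There are $D$ and $\delta>0$, depending only on $G$, such that for every $h_0$ and almost every $q\in\cP_D$ with $h=h_0+q$ admissible,
\[\|\cA^T\|\le C(h)\,T^{-1/2-\delta}.\]

(iii) If $h$ is admissible and $\mu>0$, then
\[\int\big\|\beta(\om\cdot P/T)\,\cL(\mu^2+\cL)^{-1}f\big\|\,d\om\lc T\mu^{-1/3}\|f\|.\]
\end{proposition}

Let $\cM_Tf=\sup_{1\le t\le2}|A^T_tf|$, and let $E_l$ be the spectral projection of $\cL^{1/2}$ for $[2^l,2^{l+1})$.

\begin{corollary}\label{cor}
For $T\ge2$ and $l\in\mathbb Z$,
\[\|\cM_T\|\lc T^{1/2}\|\cA^T\|+T^{-N},\qquad \|\cM_TE_l\|\lc\min\{2^lT^{-1/2},\,T^{3/2}2^{-l/3}\}.\]
\end{corollary}

\begin{proof}
We have $\cM_Tf\le\int|\widehat{\cA^Tf}(\tau)|\,d\tau$. The Cauchy--Schwarz inequality on $I_T$ gives the first bound, and also $\|\cM_Tf\|\lc T^{1/2}\int\|\beta(\om\cdot P/T)f\|\,d\om$. Now use $\|\beta(\om\cdot P/T)f\|\lc T^{-1}\|\cL^{1/2}f\|$, or part (iii) with $\mu=2^l$.
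\end{proof}

We shall need a refinement of part (i). Let $T^{-1/2}\le\ell\le\ell_0$, with $\ell_0$ a small constant. Partition $S^{d-1}$ into caps $\ka$ of diameter at most $\ell$, each containing a ball of radius $c\ell$. Define $\cA_\ka$ by restricting the $\om$-integration in $\cA^T$ to $\ka$, and put $\theta(\ka,\ka')=\ell+\operatorname{dist}(\ka,\ka')$.

\begin{proposition}\label{caps}
If $d\ge3$ and $h$ is admissible, then
\[\|\cA_\ka^*\cA_{\ka'}\|\lc T^{-1+\eps}\,\ell^{2d-4}\,\big(\ell/\theta(\ka,\ka')\big)^{1/2}.\]
\end{proposition}

The case $\ell=\ell_0$, $\ka=\ka'$ gives Proposition \ref{mainprop} (i).

\section{Background and idea of the proof}\label{idea}

By \eqref{FT}, one has to show that a given function is close to the kernel of $B(\om)=\gamma(\om)\cdot P-\tau$ for few $\om$. When the $P_j$ commute this is a sublevel set estimate, as in the velocity averaging lemma \cite{GLPS}. In general we compare two motions, the variation of $\om$ and the unitary flow of $B(\om)$, on two independent scales, as Tao and Wright \cite{TW} did for pairs of vector fields. We split the identity according to the largest iterated commutator. Each piece is left quickly by one of the two motions, so by Kato's smoothness argument \cite{Ka} that scale can be shortened at almost no cost. The step is then iterated, with the geometry chosen afresh each time, on the pattern of \cite{PrSe,ACPS}. A damping factor, in the spirit of \cite{PhSt}, records the distance from the directions normal to $\Sigma_h$.

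This gains $T^{-1/2+\eps}$, which just fails to pay for the supremum in $t$. The remaining gain comes from the perturbation. Changing $h$ shifts time by an amount depending on $\om$, and so multiplies the contributions of different caps by different oscillating factors. We exploit this with the moment method of random matrix theory. (Randomness is used for maximal operators in a different way in \cite{LP}.) The terms which survive the averaging in $q$ come from point configurations with an approximate Cayley--Bacharach property \cite{EGH}, and there are few of these.

\section{The rescaling step}\label{step}

Define $n(\om)\in\R^d$ by $n\cdot\gamma=1$ and $n\cdot d\gamma=0$. Since $h$ is admissible, $n$ is an embedding of $S^{d-1}$. We cover the sphere by finitely many patches on each of which, after permuting the indices, $s=(n_1,\dots,n_m)$ is a coordinate system. Fix a patch and $\tau\in\R$, write $\partial_\nu=\partial/\partial s_\nu$, and put
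\[B=\gamma(s)\cdot P-\tau,\qquad Q_j=P_j-\tau n_j(s)\quad(1\le j\le d).\]
Expanding the $j$th unit vector in the basis $\gamma,\partial_1\gamma,\dots,\partial_m\gamma$ gives
\begin{equation}\label{Q}
Q_j=n_jB+\sum_\nu c_{j\nu}\,\partial_\nu B
\end{equation}
with smooth scalar coefficients. For $J\subset\{1,\dots,d\}$ and $\mu>0$ let
\[\Delta=\sum_{j\in J}Q_j^2,\qquad R_\mu=\mu^2(\mu^2+\Delta)^{-1},\qquad F_\mu=1-R_\mu ,\]
where $\Delta$ is defined by its quadratic form. Then
\begin{equation}\label{RF}
\|Q_jR_\mu\|\le\mu\quad(j\in J),\qquad \|F_\mu g\|^2\le\mu^{-2}\sum_{j\in J}\|Q_jg\|^2 .
\end{equation}

Consider $L^2(G)$-valued functions $u,v$ of $s$, supported in a fixed compact subset of the patch. Norms and inner products of such functions include the integration in $s$. For $0<a,b\le1$ let $\|u\|_a=\|u\|+a\sum_\nu\|\partial_\nu u\|$, and let $\fC(a,b)\le1$ be the best constant in
\[|\jb{F_\mu u,v}|\le\fC(a,b)\,\|u\|_a\,\|\jb{bB}v\| .\]

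\begin{proposition}\label{onestep}
There is $C_0$, depending only on $d$ and $\sigma$, with the following property. For each $\rho\in(0,1)$ there are $a_\rho>0$ and $C_\rho$, independent of $\tau,\mu,J$, such that for $a\le a_\rho$ and $b\le1$,
\[\fC(a,b)\le C_0\,\rho^{1/2}\big(\fC(\rho a,b)+\fC(a,\rho b)\big)+C_\rho\,(ab\mu)^{-1}.\]
\end{proposition}

\subsection{\it A partition of unity}
On operator valued functions of $s$ consider the derivations
\[\nabla_0=i\rho b\,[B,\cdot\,],\qquad \nabla_\nu=\rho a\,\partial_\nu\quad(1\le\nu\le m).\]
For words $w$ in the letters $0,\dots,m$ define $Z_\emptyset=\rho bB$ and $Z_{\nu w}=\nabla_\nu Z_w$. Let $W$ consist of the words of length at most $3\sigma$ and one more index $*$. Set $Z_*=\Lambda$, a large number to be chosen, and $Z=(Z_w)_{w\in W}$. Each $Z_w$ has the form $-iX+c$ with $X\in\g$ and $c\in\R$. Let $S_\nu$ be the nilpotent matrix with $(S_\nu z)_w=z_{\nu w}$ for words $w$ of length less than $3\sigma$, and $(S_\nu z)_w=0$ for all other $w\in W$. We claim that
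\begin{equation}\label{closed}
\nabla_\nu Z=(S_\nu+O(a))Z,\qquad i[Z_w,Z_{w'}]=\sum_{w''\in W}O(1)\,Z_{w''},
\end{equation}
with real scalar coefficients.

Indeed, consider the $Z_w$ whose words have $j$ nonzero letters and $k-1$ zeros. By the Leibniz and Jacobi identities they span the same space as the iterated commutators of $k$ factors $\rho b(\rho a\partial)^{\alpha_i}B$ with $\sum|\alpha_i|=j$. These vanish if $k>\sigma$. If $k\le\sigma$ and the word is longer than $3\sigma$, then $j>2k$, so some $|\alpha_i|\ge3$. By curvature the first and second derivatives of $\gamma$ span $\R^d$. Hence each factor with $|\alpha_i|\ge3$ is a combination, with coefficients $O(a)$, of factors of orders one and two. Thus a longer word is a combination of words in $W$ with coefficients $O(a)$, and \eqref{closed} follows.

The same argument shows that the $Z_w$ span $-i\g$ modulo constants. So
\[L=\sum_{w\in W}Z_w^2\ge\Lambda^2\]
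is elliptic. It is therefore essentially self-adjoint on the smooth vectors of the regular representation, and its powers preserve them \cite{NS}. All computations below are made on smooth vectors and extended by density. Put
\[U_w=Z_wL^{-1/2},\qquad \psi_w=U_wU_w^*=Z_wL^{-1}Z_w,\qquad \cE=1-\sum_{w\in W}\psi_w .\]
Then $\sum U_w^*U_w=1$ and $0\le\psi_w\le1$. If a derivation $\nabla$ satisfies $\nabla Z=KZ$ with a real scalar matrix $K$, and $V=KU$, then
\begin{equation}\label{dpsi}
\nabla\psi_w=V_wU_w^*+U_wV_w^*-U_w\sum_{w'}\big(V_{w'}^*U_{w'}+U_{w'}^*V_{w'}\big)U_w^* .
\end{equation}
In particular $\|[Z_{w'},\psi_w]\|\lc1$.

\subsection{\it The commutative model}
For $0\le r\le1$ define
\[\psi_w^{0,r}=e^{irbB}\psi_we^{-irbB},\qquad \psi_w^{\nu,r}(s)=\psi_w(s+rae_\nu)\quad(\nu\ge1).\]

\begin{lemma}\label{model}
There is $C_1=C_1(\sigma)$ such that for each $\rho$, if $\Lambda$ is large and $a$ is small in terms of $\rho$, the following hold for all $s,b,\tau$ and $0\le\nu\le m$.

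(i) $\|\cE\|+\|\nabla_\nu\cE\|\le\rho$.

(ii) $(\nabla_\nu\psi_w)^2\le C_1\psi_w+\rho$ for all $w\in W$.

(iii) $\big\|\int_0^1\psi_w^{\nu,r}\,dr\big\|\le C_1\rho$ if the first letter of $w$ is $\nu$.
\end{lemma}

\begin{proof}
By \eqref{closed} we have $\pm i[Z_w,L]\lc L$. Insert this in the formula $L^{-1/2}=\frac2\pi\int_0^\infty(L+y^2)^{-1}dy$ to get
\[\pm i[Z_w,L^{-1/2}]\lc\int_0^\infty L(L+y^2)^{-2}\,dy\lc\Lambda^{-1}.\]
Thus $\|U_w-U_w^*\|\lc\Lambda^{-1}$. Also $U_w^*U_{w'}-U_{w'}^*U_w=L^{-1/2}[Z_w,Z_{w'}]L^{-1/2}$ has norm $O(\Lambda^{-1})$.

Fix $\rho$. It suffices to show that (i)--(iii) hold eventually along any sequence of parameters with $\Lambda\to0^{-1}:=\infty$ and $a\to0$. Consider the $C^*$-algebra of bounded sequences of operators, modulo those tending to $0$ in norm. In it the $U_w$ become commuting self-adjoint elements whose squares add up to $1$. They may therefore be treated as the coordinates of a point $z$ on the unit sphere of $\R^W$.

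By \eqref{closed} and \eqref{dpsi}, $\psi_w$ and $\nabla_\nu\psi_w$ become
\[z_w^2\qquad\text{and}\qquad 2z_w(S_\nu z)_w-2z_w^2\,(z\cdot S_\nu z).\]
The sums of these over $w$ are $1$ and $0$, and the second expression has modulus at most $4|z_w|$. This gives (i) and (ii).

For (iii), solve the linear differential equation in \eqref{closed}. The motion which defines $\psi_w^{\nu,r}$ replaces $Z$ by $K(r)Z$, where $K(r)=e^{rS_\nu/\rho}+O_\rho(a)$. With $V=K(r)U$ we obtain
\[\psi^{\nu,r}_w=V_w\Big(\sum_{w'}V_{w'}^*V_{w'}\Big)^{-1}V_w^* .\]
This is equicontinuous in $r$, and in the quotient it becomes $z_w(r)^2/|z(r)|^2$, where $z(r)=e^{rS_\nu/\rho}z$. Write $w=\nu w'$. Then $p(r)=z_{w'}(r)$ is a polynomial of degree at most $3\sigma$, and $z_w(r)=\rho p'(r)$. We may assume that $p$ is not constant. Then
\[\frac{z_w(r)^2}{|z(r)|^2}\le\min\Big\{1,\rho^2\Big|\frac{p'(r)}{p(r)}\Big|^2\Big\}\le\min\Big\{1,\frac{(3\sigma\rho)^2}{\operatorname{dist}(r,p^{-1}(0))^2}\Big\},\]
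where complex zeros are included. The integral of the right side is $O_\sigma(\rho)$.
\end{proof}

\subsection{\it Proof of Proposition \ref{onestep}}
Fix $\Lambda$ and $a_\rho$ according to Lemma \ref{model}. Below, $C$ depends only on $d$ and $\sigma$.

Suppose that $w$ begins with a letter $\nu\ge1$. By (iii), for any $g$,
\[\int_0^1\|\psi_w^{1/2}g(\cdot-rae_\nu)\|^2\,dr\le C\rho\|g\|^2 .\]
Write $u(s)=u(s-rae_\nu)+\int_0^ra\,\partial_\nu u(s-r'ae_\nu)\,dr'$ and average in $r$. This gives $\|\psi_w^{1/2}u\|\le C\rho^{1/2}\|u\|_a$. Together with (ii) and the product rule it yields
\begin{equation}\label{Astep}
\|\psi_wu\|_{\rho a}\le C\rho^{1/2}\|u\|_a .
\end{equation}
By (i) the same bound holds for $\cE u$.

If $w$ begins with $0$, the same argument with $e^{-irbB}$ in place of the translation gives $\|\psi_w^{1/2}v\|\le C\rho^{1/2}\|\jb{bB}v\|$. For the empty word this is immediate, since $\|\psi_\emptyset^{1/2}v\|\le\rho\|bBv\|$. In both cases (ii) yields
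\begin{equation}\label{Bstep}
\|\jb{\rho bB}\psi_wv\|\le C\rho^{1/2}\|\jb{bB}v\| .
\end{equation}

By \eqref{Q}, $\rho^2abQ_j$ is a bounded combination of the $Z_w$. Hence $[Q_j,\psi_w]$ and $Q_j\psi_*$ have norm $O_\rho((ab)^{-1})$. Since
\[[F_\mu,\psi_w]=\mu^{-2}\sum_{j\in J}R_\mu\big(Q_j[Q_j,\psi_w]+[Q_j,\psi_w]Q_j\big)R_\mu ,\]
it follows from \eqref{RF} that
\begin{equation}\label{err}
\|[F_\mu,\psi_w]\|+\|F_\mu\psi_*\|\le C_\rho(ab\mu)^{-1}.
\end{equation}

Now insert $u=\cE u+\sum_w\psi_wu$ in $\jb{F_\mu u,v}$. The terms covered by \eqref{Astep} are estimated with $\fC(\rho a,b)$. In those covered by \eqref{Bstep} we commute $\psi_w$ past $F_\mu$, move it onto $v$, and use $\fC(a,\rho b)$. The commutators and the term $w=*$ are controlled by \eqref{err}. \qed

\section{Proof of Propositions \ref{mainprop} and \ref{caps}}\label{proofs}

\subsection{\it Iteration}
Choose $\rho$ with $2C_0\le\rho^{-\eps}$. Let $\fC^*(y)$ be the supremum of $\fC(a,b)$ over $a\le a_\rho$, $b\le1$ with $ab\mu\ge y$. Then $\fC^*\le1$ and
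\[\fC^*(y)\le\rho^{1/2-\eps}\,\fC^*(\rho y)+C_\rho/y .\]
Iterating until the argument drops below $1$ gives $\fC^*(y)\lc y^{-1/2+\eps}$. Since $\fC(a,1)$ is nonincreasing in $a$, we obtain
\begin{equation}\label{damped}
\|\jb B^{-1}F_\mu u\|\lc(a\mu)^{-1/2+\eps}\|u\|_a,\qquad0<a\le1 .
\end{equation}
Take $\tau=0$, $J=\{1,\dots,d\}$, $a=1$, and $u$ equal to $f$ times a cutoff in $s$. Then $\Delta=\cL$ and $|\beta(\om\cdot P/T)|\lc T\jb B^{-1}$. This proves Proposition \ref{mainprop} (iii).

\subsection{\it Estimates on caps}
Let $\tau\in I_T$. Let $\phi_\ka$ be a cutoff at scale $\ell$ which equals $1$ on $\ka$. We first show that
\begin{equation}\label{cap1}
\int_\ka\|\jb B^{-1}g\|^2\,d\om\lc\ell^{m-2}\,T^{-1+\eps}\|g\|^2,\qquad g\in L^2(G).
\end{equation}

Take $J=\{1,2\}$, so that $\Delta=(P_1-\zeta_1)^2+(P_2-\zeta_2)^2$ with $\zeta=\tau(s_1,s_2)$. Let $\nu_y$ be the heat measure of $X_1^2+X_2^2$ at time $y$, and let $\bar x\in\R^2$ denote the first two horizontal coordinates of $x$. Then
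\[0\le\jb{e^{-y\Delta}g,g}=\int_Ge^{-i\zeta\cdot\bar x}\,\jb{g(\cdot\,x),g}\,d\nu_y(x).\]
The image of $\nu_y$ under $x\mapsto\bar x$ is Gaussian. So this function of $\zeta$ is the Fourier transform of a density bounded by $(4\pi y)^{-1}\|g\|^2$. Being nonnegative, it has integral at most $\pi y^{-1}\|g\|^2$. As $R_\mu^2=\mu^4\int_0^\infty ye^{-y\mu^2}e^{-y\Delta}dy$, we get $\int\|R_\mu g\|^2d\zeta\le\pi\mu^2\|g\|^2$.

Moreover $\partial_\nu R_\mu=2\tau\mu^{-2}R_\mu Q_\nu R_\mu$ for $\nu=1,2$, and the other derivatives vanish. Therefore
\begin{equation}\label{planch}
\|\phi_\ka R_\mu g\|_{\mu/T}\lc\ell^{(m-2)/2}\,(\mu/T)\,\|g\|,\qquad\mu\le\ell T .
\end{equation}
Let $\mu$ run through the numbers $2^jT^{1/2}$, $j\ge0$, and let $\mu_1$ be the largest of these not exceeding $\ell T$. Since $R_{2\mu}-R_\mu=\frac34F_\mu R_{2\mu}$,
\[g=R_{T^{1/2}}\,g+\tfrac34\sum_{\mu<\mu_1}F_\mu R_{2\mu}g+F_{\mu_1}g .\]
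Multiply by $\phi_\ka$. Apply \eqref{planch} to the first term. To each of the $O(\log T)$ middle terms apply \eqref{damped} with $a=\mu/T$, and then \eqref{planch}. To the last term apply \eqref{damped} with $a=\ell$. Every term contributes $O(\ell^{(m-2)/2}T^{-1/2+\eps}\|g\|)$, which proves \eqref{cap1}.

Next let $\ell\le\theta\lc1$. Suppose that for some $j$ the $P_j$-spectrum of $g$ has distance at least $c\theta T$ from $\tau n_j(s)$, for all $s$ in the support of $\phi_\ka$. Take $J=\{j\}$, $\mu=\theta T$ and $u=\phi_\ka(1+\mu^2Q_j^{-2})g$. Then $F_\mu u=\phi_\ka g$ and $\|u\|_\ell\lc\ell^{m/2}\|g\|$. So \eqref{damped} improves \eqref{cap1} to
\begin{equation}\label{cap2}
\int_\ka\|\jb B^{-1}g\|^2\,d\om\lc(\ell/\theta)\,\ell^{m-2}\,T^{-1+\eps}\|g\|^2 .
\end{equation}

The operator in \eqref{FT} has the form $\jb B^{-1}K\jb B^{-1}$ with $\|K\|\lc1$, and $\int\|\jb B^{-1}f\|^2d\tau=\pi\|f\|^2$. By the Cauchy--Schwarz inequality, for $g\in L^2(G\times\R)$,
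\begin{equation}\label{adj}
\|\cA_\ka^*g\|^2\lc\ell^m\int_{I_T}\int_\ka\|\jb B^{-1}\widehat g(\tau)\|^2\,d\om\,d\tau+T^{-N}\|g\|^2 .
\end{equation}
Thus $\|\cA_\ka\|^2\lc\ell^{2d-4}T^{-1+\eps}$. This is Proposition \ref{caps} when $\theta=\theta(\ka,\ka')\lc\ell$.

If $\theta\gg\ell$, there are $j$ and $c_0\in\R$ such that the values of $n_j$ on the supports of $\phi_\ka$ and $\phi_{\ka'}$ lie on opposite sides of $c_0$, at distance at least $c\theta$ from it. Let $\Pi$ act on $\widehat g(\tau)$ as the spectral projection of $P_j/\tau$ for the half-line with endpoint $c_0$ on the side of $\ka$. By \eqref{cap2} and \eqref{adj}, both $\|\cA_{\ka'}^*\Pi\|^2$ and $\|\cA_\ka^*(1-\Pi)\|^2$ are $O((\ell/\theta)\ell^{2d-4}T^{-1+\eps})$. Writing
\[\cA_\ka^*\cA_{\ka'}=\cA_\ka^*\Pi\cA_{\ka'}+\cA_\ka^*(1-\Pi)\cA_{\ka'}\]
completes the proof of Proposition \ref{caps}. \qed

\subsection{\it Averaging over the perturbation}
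We prove Proposition \ref{mainprop} (ii). Let $d_*$ be the homogeneous dimension of $G$. For an even integer $k$ put
\[D=2\lceil\sqrt{2k}\,\rceil,\qquad\delta=\frac1{48dD},\qquad\ell=T^{-1/(3D)} .\]
Since $D=O(\sqrt k)$, we can fix $k$ so large that $7d_*\le2\delta k$. Let $\varrho\ge0$ be a smooth function with compact support in the open set of $q\in\cP_D$ for which $h_0+q$ is admissible. We may assume that $T$ is large.

Restrict the $r$-integration in \eqref{AT} to a large fixed interval, independent of $q\in\operatorname{supp}\varrho$. This changes $\cA^T$ and each $\cA_\ka$ by $O(T^{-N})$ in norm, and we keep the notation. Let $\phi\ge0$ be a test function on $G$ with integral $1$, let $\phi_T$ be its $L^1$-normalized dilate at scale $T^{-7}$, and put $\Phi f=f*\phi_T$. Each point of $\operatorname{supp}\phi_T$ is a product of boundedly many horizontal steps of length $O(T^{-7})$. Hence $\|(1-\Phi^*)g\|\lc T^{-7}\|\cL^{1/2}g\|$. Split the identity as $\cL(\mu^2+\cL)^{-1}+\mu^2(\mu^2+\cL)^{-1}$ with $\mu=T^6$, and use part (iii). This gives
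\[\|\cA^T(1-\Phi)\|\lc T^{-1},\]
so it suffices to estimate $\cA^T\Phi$.

The operator $(\Phi^*(\cA^T)^*\cA^T\Phi)^{k/2}$ has norm $\|\cA^T\Phi\|^k$. It is the convolution with a function $K$ supported in a fixed compact set. Hence
\[\|\cA^T\Phi\|^{2k}\le\|K\|_{L^1}^2\lc\|K\|_{L^2}^2=\sum_{\vec\ka}I(\vec\ka,q),\]
where $\vec\ka=(\ka_1,\dots,\ka_{2k})$ runs over all tuples of caps and
\[I(\vec\ka,q)=\big\langle\cA_{\ka_1}^*\cA_{\ka_2}\,\Phi\Phi^*\,\cA_{\ka_3}^*\cA_{\ka_4}\cdots\Phi\Phi^*\,\cA_{\ka_{2k-1}}^*\cA_{\ka_{2k}}\phi_T,\ \phi_T\big\rangle .\]

Write out $I(\vec\ka,q)$ using \eqref{AT} and the definition of $k_T$. It is an integral over $\om_j\in\ka_j$, over bounded ranges of $r_j$ and $t_j$, and over $T/2\le|\zeta_j|\le2T$. Here $t_{2i-1}=t_{2i}\in[\frac12,3]$. The integrand is $O(T^{7d_*})$, and it depends on $q$ only through the factor $e^{i\Psi(q)}$, where
\[\Psi(q)=\sum_{j=1}^{2k}\zeta_jt_j\,e^{h_0(\om_j)+q(\om_j)} .\]
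The derivative of $\Psi$ in the direction $p\in\cP_D$ is $T\sum_jc_jp(\om_j)$, where $C_2^{-1}\le|c_j|\le C_2$ for a fixed $C_2$. All derivatives of $\Psi$ are $O(T)$.

Let $\cZ$ be the set in Lemma \ref{cover}, and note that $\ell^D=T^{-1/3}$. Call $\vec\ka$ \emph{resonant} if $\ka_1\times\dots\times\ka_{2k}$ meets $\cZ$. If $\vec\ka$ is not resonant, then $|\nabla\Psi|\ge T^{2/3}$ throughout, and each integration by parts in $q$ gains $T^{-1/3}$. So $\int\varrho(q)I(\vec\ka,q)\,dq=O(T^{-N})$ for such $\vec\ka$.

For resonant $\vec\ka$ we use Proposition \ref{caps}. With $\theta_i=\theta(\ka_{2i-1},\ka_{2i})$ it gives
\[|I(\vec\ka,q)|\lc T^{7d_*}\big(T^{-1+\eps}\ell^{2d-4}\big)^k\prod_{i=1}^k(\ell/\theta_i)^{1/2}.\]
By Lemma \ref{cover} there are $O(\ell^{-dk})$ resonant tuples. The sum of $\prod_i(\ell/\theta_i)^d$ over all tuples is $O(\ell^{-(d-1)k})$. H\"older's inequality with exponent $2d$ therefore gives
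\[\sum_{\vec\ka\ \mathrm{resonant}}\ \prod_{i=1}^k(\ell/\theta_i)^{1/2}\lc\ell^{-dk+k/(2d)} .\]
Now $d\ge4$ and $\ell^{1/(2d)}=T^{-8\delta}$. Taking $\eps=2\delta$, we conclude that
\[\int\varrho(q)\,\|\cA^T\Phi\|^{2k}\,dq\lc T^{7d_*}\big(T^{-1+\eps}\,\ell^{\,d-4+1/(2d)}\big)^k\le T^{-(1+4\delta)k}.\]
Hence $\sum_T(T^{1/2+\delta}\|\cA^T\Phi\|)^{2k}$ is integrable against $\varrho$, and so is finite for almost every $q$ with $\varrho(q)>0$. Countably many choices of $\varrho$ cover all admissible $q$. \qed

\section{Estimates for the global maximal operator}\label{global}

Let $\cM_{T,j}$ be obtained from $\cM_T$ by conjugation with a dilation, so that it concerns the radii $2^j\le t\le2^{j+1}$. Put $M^Tf=\sup_{j\in\mathbb Z}\cM_{T,j}f$. For Schwartz functions we have $M_hf\le\sum_{T\ge1}M^Tf$.

The kernel in \eqref{AT} satisfies $|k_T(r-te^{h(\om)})|\lc T(1+|r|)^{-2}$ for $1\le t\le2$. So $M^Tf$ is dominated by $T$ times the average over $\om$ of the one-dimensional Hardy--Littlewood maximal functions of $f$ along the lines $x\exp(\R\om)$. Hence
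\begin{equation}\label{crude}
\|M^T\|_{L^p\to L^p}\lc_pT,\qquad1<p\le\infty .
\end{equation}

Let $h$ be as in Proposition \ref{mainprop} (ii), and let $T\ge2$. By homogeneity
\[\|\cM_{T,j}f\|\le\sum_l\|\cM_TE_l\|\,\|E_{l-j}f\| .\]
Take the $\ell^2$ norm in $j$ and use Corollary \ref{cor}. This gives
\[\|M^T\|\le\sum_{l\in\mathbb Z}\|\cM_TE_l\|\lc\sum_{l\in\mathbb Z}\min\{T^{-\delta},\,2^l,\,T^{3/2}2^{-l/3}\}\lc T^{-\delta}\log T .\]
Interpolation with \eqref{crude}, for exponents close to $1$, shows that the $L^p$ norms of the $M^T$ are summable when
\[p_0:=\frac{2+2\delta}{1+2\delta}<p\le2 .\]
The range $p>2$ follows from the trivial $L^\infty$ bound for $M_h$. This proves Theorem \ref{main}.

For arbitrary admissible $h$ and $d\ge3$, Proposition \ref{mainprop} (i) and Corollary \ref{cor} give
\[\sum_{T\ge2}\|\cM_TE_l\|\lc\sum_{T\ge2}\min\{T^\eps,\,2^lT^{-1/2}\}\lc\min\{2^l,\,2^{2\eps l}\}.\]
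Summing in $l$, and using \eqref{crude} for $T=1$, proves Theorem \ref{every}. \qed

\section{The Euclidean sphere}\label{sphere}

We prove Theorem \ref{counter}. By interpolation with $L^\infty$ it suffices to treat $p=2$. The notation in this section is independent of the earlier ones.

We use the transference principle \cite{CW}. If $M_0$ is bounded on $L^2(G)$, then for every measure preserving action of $G$ the corresponding maximal operator over $1\le t\le2$ is bounded on $L^2$, with at most the same norm. We construct actions of one fixed group, depending on a small $\eta>0$, in which Stein's logarithmic divergence \cite{St} occurs at $p=2$. Put $\epsilon=\eta^2$.

\subsection{\it The action}
Use coordinates $(x,a,s,b,u)$, with $x=(x_1,x')\in\R^d$, with $a,b\in\R^{d-1}$ indexed by $2,\dots,d$, and with $s,u\in\R$. Define the polynomials
\[\alpha(\xi)=\xi^{14}(1-\xi)^{14},\qquad\Gamma(\xi)=c\int_0^\xi y^{14}\alpha(y)\,dy,\]
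where $c$ is chosen so that $\Gamma(1)=1$. Since $\xi^{28}$ divides $\Gamma$,
\[\widehat s=(1-x_1)^{28}s+x_1^{-28}\,\Gamma(x_1)\,|a|^2\]
is a polynomial. Let $\varphi(\xi,s)=(\xi s-\eta)^7(1-\xi)^{197}$. Its $\xi$-derivative has degree $7$ in $s$ and is divisible by $(1-\xi)^{7\cdot28}$. So there is a polynomial $\widetilde\varphi$, with bounded coefficients, such that
\[\partial_\xi\varphi(\xi,s)=\widetilde\varphi\big(\xi,(1-\xi)^{28}s\big).\]
Finally let $I(y)=\frac12y^8(1-y)^{205}(1+204y)$, and define a polynomial $\varpi$ by $I^{(8)}(y)=7!\,(1-y)^{197}\varpi(y)$. Taylor's formula at $1$ gives
\begin{equation}\label{I}
\int_y^1(\xi-y)^7(1-\xi)^{197}\varpi(\xi)\,d\xi=I(y)=\tfrac12y^8\big(1-y+O(y^2)\big).
\end{equation}

Set $V_1=\partial_{x_1}$ and, for $2\le j\le d$,
\[V_j=\partial_{x_j}+\alpha'(x_1)\,\partial_{a_j}-c\,x_1^{14}a_j\,\partial_s+\widetilde\varphi(x_1,\widehat s)\,\partial_{b_j}+\eta^{-8}\varpi(x_1)\,b_j\,\partial_u .\]
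Each coefficient is a polynomial in the preceding variables. We can thus give weights to $x,a,s,b,u$, independently of $d$ and $\eta$, so that each $V_j$ lowers the weighted degree of polynomials. Consequently the $V_j$ generate a nilpotent Lie algebra of step at most an absolute constant $\sigma_0$. They integrate to an action of the free nilpotent group of step $\sigma_0$ by triangular polynomial maps, which preserve Lebesgue measure.

\subsection{\it The spheres}
For $2\le s\le3$ let
\[H(s)=\eta^{-8}s^7I(\eta/s)=\frac{1-\eta/s}{2s}+O(\epsilon).\]
Let $X$ be the set of points $(\xi_0,x_0',a_0,s_0,b_0,u_0)$ with
\begin{gather*}
2\le s_0\le3,\qquad|\xi_0-\eta/s_0|\le\epsilon,\qquad|x_0'|\le1,\\
|a_0|,\,|b_0|\le\eta^{14},\qquad|u_0+(s_0-1)H(s_0)|\le\epsilon .
\end{gather*}
Then $|X|\approx\epsilon^2\eta^{28(d-1)}$.

Start at a point of $X$ and follow the field $\om\cdot V$, where $\om_1>0$. Put $v=\om'/\om_1$ and $r=|v|^2$, and assume $r\le3$. We use $\xi=x_1\le2$ as the parameter. Since $\alpha(\xi_0)$, $\Gamma(\xi_0)$ and $\varphi(\xi_0,s_0)$ are $O(\eta^{14})$, successive integration gives
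\[a=\alpha(\xi)v,\qquad s=s_0-r\Gamma(\xi),\qquad\widehat s=(1-\xi)^{28}s_0,\qquad b=\varphi(\xi,s_0)v,\]
each up to an error $O(\eta^{14})$. The equation for $u$ and \eqref{I} then show that whenever $x_1=1+O(\epsilon)$,
\begin{equation}\label{end}
a,b=O(\eta^{14}),\qquad s=s_0-r+O(\eta^{14}),\qquad u=u_0+rH(s_0)+O(\epsilon^3).
\end{equation}
Here we used $\eta^{-8}\eta^{14}=\epsilon^3$.

For the given point of $X$ choose
\[r_0=-u_0/H(s_0)=s_0-1+O(\epsilon),\qquad t=(1-\xi_0)\sqrt{1+r_0}\in[1,2].\]
After time $t$ we have $x_1=\xi_0+t/\sqrt{1+r}$, which equals $1$ at $r=r_0$. So the function $u_0+rH(s_0)+x_1-1$ of $r$ vanishes at $r_0$. For $|r-r_0|\le\epsilon$ its derivative is
\[H(s_0)-\frac{x_1-\xi_0}{2(1+r)}=O(\epsilon).\]
This cancellation is the purpose of the construction. Together with \eqref{end} it shows the following. If $\epsilon^2\le w\le\epsilon$ and $|r-r_0|\le w$, the endpoint lies in
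\begin{multline*}
\Omega_w=\big\{|x_1-1|<Cw,\ |x'|<C,\ |a|,|b|<C\eta^{14},\\ |s-1|<C\epsilon,\ |u+x_1-1|<C\epsilon w\big\}.
\end{multline*}
The directions $\om$ with $|r-r_0|\le w$ have measure comparable to $w$. The sets $\Omega_w$ are nested, and $|\Omega_w|\approx w^2|X|$.

Let $f=\sum_ww^{-1}\mathbf 1_{\Omega_w}$, summed over the $n\approx\log(1/\epsilon)$ dyadic numbers $w\in[\epsilon^2,\epsilon]$. Then $\|f\|_2^2\lc n|X|$. The radius $t$ does not depend on $w$, so the maximal function of $f$ is at least a constant times $n$ on $X$. The $L^2$ norm of the maximal operator is therefore at least a constant times $\sqrt n$. Letting $\eta\to0$ proves Theorem \ref{counter}. \qed

\appendix
\section{\it A covering lemma}

We fix a Euclidean norm on $\cP_D$. We use semialgebraic choice and cell decomposition \cite{vdD}, and the fact that a bounded semialgebraic set of dimension $e$ can be covered by $O(\ell^{-e})$ balls of radius $\ell$ \cite{YC}.

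\begin{lemma}\label{cover}
Let $k\ge1$, $D=2\lceil\sqrt{2k}\,\rceil$, $C_2\ge1$ and $0<\ell<1$. Let $\cZ$ be the set of $(\om_1,\dots,\om_{2k})\in(S^{d-1})^{2k}$ for which there are real $c_j$, with $C_2^{-1}\le|c_j|\le C_2$, such that
\[\Big|\sum_{j=1}^{2k}c_j\,p(\om_j)\Big|\le\ell^D\|p\|\qquad\text{for all }p\in\cP_D .\]
Then $\cZ$ can be covered by $C(k,d,C_2)\,\ell^{-dk}$ balls of radius $\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is small. We show that half of the points lie near curves determined by the other half. Fix a point of $\cZ$.

{\it Step 1.} Let $E:\cP_{D/2}\to\R^{2k}$ be evaluation at the $\om_j$, and let $\varsigma$ be its $(k+1)$st singular value. If $\varsigma>0$, there is a subspace $V\subset\R^{2k}$ of dimension $k+1$ in which every $y$ equals $Ep$ for some $p$ with $\|p\|\le|y|/\varsigma$. Counting dimensions, we find a unit vector $y\in V$ such that $y'=(c_jy_j)_j$ also lies in $V$. Apply the hypothesis to the product of the polynomials corresponding to $y$ and $y'$. It gives $\sum c_j^2y_j^2\lc\ell^D/\varsigma^2$, so $\varsigma\lc\ell^{D/2}$.

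Thus there is a $k$-dimensional subspace $V_0$ such that $\operatorname{dist}(Ep,V_0)\lc\ell^{D/2}\|p\|$ for all $p$. Choose a set $S$ of $k$ indices for which the Pl\"ucker coordinate of $V_0$ is largest in modulus. Then the coordinates in $S$ control the norm on $V_0$. Hence, if $p\in\cP_{D/2}$ vanishes at $\om_j$ for all $j\in S$, then
\begin{equation}\label{small}
|p(\om_j)|\lc\ell^{D/2}\|p\|\qquad\text{for all }j .
\end{equation}

{\it Step 2.} There are more than $k$ monomials of degree at most $D/2$ in two variables. So for each pair $\{a,b\}\subset\{1,\dots,d\}$ there is a polynomial $p_{ab}\in\cP_{D/2}$ of norm one, depending only on the $a$th and $b$th coordinates, which vanishes at $\om_j$ for $j\in S$. We choose it semialgebraically in $(\om_j)_{j\in S}$. Let $C_{ab}\subset\R^2$ be the union of the zero sets of those derivatives of $p_{ab}$, of any order $\ge0$, which do not vanish identically.

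We claim that the projection $x\in\R^2$ of each $\om_j$ is within $O(\ell)$ of $C_{ab}$. Some derivative $\partial^\alpha p_{ab}$ has modulus $\gtrsim1$ at $x$, and hence on the disc of radius $C'\ell$ about $x$. Suppose that this disc misses $C_{ab}$, so that all nonzero derivatives have constant sign on it. If a function of constant sign on a disc of radius $r$ has a partial derivative of modulus at least $\lambda$ there, then its own modulus is at least $\lambda r/2$ on the concentric disc of radius $r/2$. Using this $|\alpha|$ times we get $|p_{ab}(x)|\gtrsim(C'\ell)^{D/2}$. For large $C'$ this contradicts \eqref{small}.

{\it Step 3.} Cut $C_{ab}\cap[-2,2]^2$ into points and smooth arcs on which the modulus of the slope stays on one side of $1$. In this way it is covered by boundedly many graphs of $1$-Lipschitz functions on $\R$, each over one of the two axes. By cell decomposition these functions can be taken semialgebraic, jointly with the parameters $(\om_j)_{j\in S}$.

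Fix $j\notin S$. For every pair $\{a,b\}$, one of the two coordinates of $\om_j$ is, up to $O(\ell)$, one of these functions of the other. This orients each pair and so defines a tournament on $\{1,\dots,d\}$. Every tournament has a Hamiltonian path. Composing the functions along such a path shows that $\om_j$ is within $O(\ell)$ of one of boundedly many curves, which depend semialgebraically on $(\om_i)_{i\in S}$ alone.

Hence $\cZ$ lies within $O(\ell)$ of a bounded semialgebraic set, independent of $\ell$, of dimension at most $(d-1)k+k=dk$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACPS} T.C. Anderson, L. Cladek, M. Pramanik, A. Seeger, \emph{Spherical means on the Heisenberg group: stability of a maximal function estimate,} J. Anal. Math. 145 (2021), 1--28.

\bibitem{Ch} M. Christ, \emph{Hilbert transforms along curves. I. Nilpotent groups,} Ann. of Math. 122 (1985), 575--596.

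\bibitem{CNSW} M. Christ, A. Nagel, E.M. Stein, S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry,} Ann. of Math. 150 (1999), 489--577.

\bibitem{CW} R.R. Coifman, G. Weiss, Transference methods in analysis. CBMS Regional Conference Series 31, Amer. Math. Soc., 1977.

\bibitem{vdD} L. van den Dries, Tame topology and o-minimal structures. Cambridge University Press, 1998.

\bibitem{EGH} D. Eisenbud, M. Green, J. Harris, \emph{Cayley--Bacharach theorems and conjectures,} Bull. Amer. Math. Soc. 33 (1996), 295--324.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation,} J. Funct. Anal. 76 (1988), 110--125.

\bibitem{GHW} A. Govindan Sheri, J. Hickman, J. Wright, \emph{Lacunary maximal functions on homogeneous groups,} J. Funct. Anal. 286 (2024).

\bibitem{HSY} B.R. Hunt, T. Sauer, J.A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces,} Bull. Amer. Math. Soc. 27 (1992), 217--238.

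\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators,} Math. Ann. 162 (1966), 258--279.

\bibitem{Kim} J. Kim, \emph{Spherical averages on nilpotent groups,} arXiv:2610.36828.

\bibitem{LP} I. \L aba, M. Pramanik, \emph{Maximal operators and differentiation theorems for sparse sets,} Duke Math. J. 158 (2011), 347--411.

\bibitem{MS} D. M\"uller, A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups,} Israel J. Math. 141 (2004), 315--340.

\bibitem{NaTh} E.K. Narayanan, S. Thangavelu, \emph{An optimal theorem for the spherical maximal operator on the Heisenberg group,} Israel J. Math. 144 (2004), 211--219.

\bibitem{NS} E. Nelson, W.F. Stinespring, \emph{Representation of elliptic operators in an enveloping algebra,} Amer. J. Math. 81 (1959), 547--560.

\bibitem{NeTh} A. Nevo, S. Thangavelu, \emph{Pointwise ergodic theorems for radial averages on the Heisenberg group,} Adv. Math. 127 (1997), 307--334.

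\bibitem{PhSt} D.H. Phong, E.M. Stein, \emph{Damped oscillatory integral operators with analytic phases,} Adv. Math. 134 (1998), 146--177.

\bibitem{PrSe} M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators,} Amer. J. Math. 129 (2007), 61--103.

\bibitem{RSS} J. Roos, A. Seeger, R. Srivastava, \emph{Lebesgue space estimates for spherical maximal functions on Heisenberg groups,} Int. Math. Res. Not. (2022), 19222--19257.

\bibitem{Ryu} J. Ryu, \emph{Perturbed Nevo--Thangavelu maximal functions on two-step nilpotent groups,} arXiv:2611.28400.

\bibitem{RS1} J. Ryu, A. Seeger, \emph{Spherical maximal functions on two step nilpotent Lie groups,} Adv. Math. 453 (2024), 109846.

\bibitem{RS2} J. Ryu, A. Seeger, \emph{Failure of stability of a maximal operator bound for perturbed Nevo--Thangavelu means,} Mathematika 72 (2026), e70090.

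\bibitem{St} E.M. Stein, \emph{Maximal functions. I. Spherical means,} Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

\bibitem{TW} T. Tao, J. Wright, \emph{$L^p$ improving bounds for averages along curves,} J. Amer. Math. Soc. 16 (2003), 605--638.

\bibitem{YC} Y. Yomdin, G. Comte, Tame geometry with application in smooth analysis. Lecture Notes in Mathematics 1834, Springer, 2004.

\end{thebibliography}
\end{document}
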